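\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\kk}{\Bbbk}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\EA}{\operatorname{EA}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sec}{\operatorname{Sec}}
\newcommand{\chara}{\operatorname{char}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{ques}[thm]{Question}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\title{Straightening affine spaces with two extra coordinates}
\author{Claude}
\date{Autonomous unpublished manuscript}
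\subjclass[2020]{14R10, 14N05, 13B25}
\keywords{Embedding problem, tame automorphisms, secant variety, conductor, local-global principle}

\begin{document}

\begin{abstract}
A closed embedding of $\AA^n$ into $\AA^m$ can be made linear by a polynomial change of coordinates when $m\geq 2n+2$. In smaller codimension this can fail, and the known remedies enlarge the ambient space by a number of coordinates that grows with $n$. How many extra coordinates are really needed? We show that in characteristic zero two suffice in every codimension at least three, and five suffice in all cases. The change of coordinates can be taken to be tame. In particular, every polynomial automorphism of $\AA^n$ is the restriction of a tame automorphism of $\AA^{n+5}$. We also treat positive characteristic and families of embeddings.
\end{abstract}

\maketitle

\section{Introduction}

Repeated projection from points off the secant variety embeds any smooth affine variety of dimension $d$ in $\AA^{2d+1}$. Dufresne and Jeffries \cite{DJ} ask how far below this bound one can go, in particular for injective maps of toric varieties. Their upper bounds come from projecting a given embedding, and G\"orlach \cite{Gor} showed that linear projections do not always reach the smallest ambient space. In the affine setting one may apply a polynomial change of coordinates before projecting. Whether this reaches the smallest ambient space is a hard question even for the simplest toric variety, affine space itself. It is then known as the embedding problem, see \cite{Kraft}.

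\begin{ques}\label{q-rect}
Let $f\colon\AA^n\to\AA^m$ be a closed embedding. Is $f$ \emph{rectifiable}, that is, does some automorphism $\Phi$ of $\AA^m$ satisfy $\Phi(f(x))=(x,0,\dots,0)$?
\end{ques}

The answer is yes for lines in the plane in characteristic zero \cite{AM,Suz}. It is also yes when $m\geq 2n+2$, by a theorem of Jelonek, Kaliman, Nori and Srinivas \cite{Jel,Kal,Sri}. In that range $\Phi$ can be chosen to be a product of \emph{elementary} automorphisms, each of which adds to one coordinate a polynomial in the others. In general the answer is no. Real polynomial knots give counterexamples over $\mathbb{R}$ \cite{Sha}, and the recent preprint \cite{OAI} gives complex counterexamples with $m=n+1$ for every $n\geq3$. We refer to \cite{WW} for recent work on invariants of embeddings.

Every embedding becomes rectifiable once the ambient space is enlarged enough, which leads to a quantitative problem.

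\begin{ques}\label{q-stable}
What is the smallest $M$ such that $(f,0,\dots,0)\colon\AA^n\to\AA^M$ is rectifiable?
\end{ques}

The theorem just quoted shows that any $M\geq \max\{m,2n+2\}$ will do, and an elementary argument shows that $M=m+n$ will do (Example~\ref{eg-swap}). To our knowledge these are the best general bounds in the literature. In a fixed codimension, both require about $n$ extra coordinates. We prove that an absolute constant is enough.

\begin{thm}\label{thm-main}
Let $f\colon\AA^n\to\AA^m$ be a closed embedding over an infinite field $\kk$. There is a product $\Phi$ of elementary automorphisms of $\AA^M$ with
\[\Phi(f(x),0,\dots,0)=(x,0,\dots,0)\]
in each of the following cases:
\begin{enumerate}
\item $\chara\kk=0$, $M\geq m+2$ and $M\geq n+5$;
\item $\chara\kk$ is arbitrary, $M\geq m+4$ and $M\geq n+7$.
\end{enumerate}
\end{thm}

Thus, in characteristic zero, two extra coordinates rectify every embedding of codimension at least three, and four rectify every hypersurface isomorphic to an affine space. Because $\Phi$ is a product of elementary automorphisms, the statement has content even when $m=n$: \emph{every polynomial automorphism of $\AA^n$ is the restriction of a tame automorphism of $\AA^{n+5}$}. The examples of \cite{OAI}, and the wild automorphisms of \cite{SU}, show that the extra coordinates cannot be dropped in general. We do not claim that our constants are optimal, and we do not decide Question~\ref{q-rect} itself in codimension at least three. In codimension at least five, we reduce it to a question about projections: $f$ is rectifiable if and only if, after a change of coordinates, two coordinates can be forgotten. In particular, $f$ is rectifiable as soon as its secant variety has codimension at least two (Corollary~\ref{cor-secant}).

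The classical proof replaces the coordinates of $f$ one at a time. It needs the remaining coordinates to give an embedding at each step, and this is what forces $m\geq 2n+2$. Below that bound the remaining coordinates fail to separate points along a \emph{double point locus}, which plays the role of the separating variety in \cite{DJ}. We do not try to remove this locus. In codimension at least three it can be moved off any given point, and this turns out to be enough.

We deform $f$ to its linear part, letting different points of $\AA^n$ be at different stages of the deformation. One extra coordinate records the stage as a function $\tau$ on $\AA^n$. The other holds a function $r$ that vanishes on the double point locus. The classical argument then applies after dividing by $r$, and it allows us to advance $\tau$ by a high power of $r$. Afterwards $r$ can be erased and replaced by another function. A partition of unity on $\AA^n$ takes $\tau$ from $0$ to $1$, and the same two coordinates serve for all of its terms.

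Several ingredients are borrowed. The replacement of coordinates comes from \cite{Jel,Kal,Sri}. The use of a partition of unity follows Quillen \cite{Qui}, and Bass, Connell and Wright \cite{BCW} in the nonlinear setting. Our way of clearing denominators adapts Suslin's argument for matrices \cite{Sus}, using the identity behind Derksen's theorem \cite[\S5.2]{vdE} and commutators as in \cite{Smi,BEW}. In those local-global principles one localizes on a base ring that the automorphisms fix. The new point here is a local-global principle on the embedded variety itself (Theorem~\ref{thm-localglobal}).

In Section~\ref{sec-setup} we fix notation and introduce isotopies. Section~\ref{sec-double} shows that the double point locus can be moved, and Section~\ref{sec-denom} shows how to clear denominators in products of elementary automorphisms. In Section~\ref{sec-bounds} we prove the local-global principle and deduce Theorem~\ref{thm-main}, in a version for families. Section~\ref{sec-conseq} contains the applications.

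\section{Set up and notation}\label{sec-setup}

Throughout, $\kk$ is an infinite field. Points, fibers and dimensions are taken over an algebraic closure $\overline{\kk}$. A statement holds for a \emph{general} point of an affine space if it holds on a dense open subset. Such a subset always contains $\kk$-points. We put
\[\kappa=2\ \text{ if }\chara\kk=0,\qquad \kappa=4\ \text{ otherwise}.\]
We write $0^j$ for a string of $j$ zeros, and $x=(x_1,\dots,x_n)$ with $n\geq 1$.

Let $R$ be a $\kk$-algebra. A polynomial \emph{omits} a variable if that variable does not occur in it. If $g\in R[y_1,\dots,y_M]$ omits $y_i$, then $e_i(g)$ denotes the automorphism of $\AA^M_R$ that adds $g$ to the $i$th coordinate. These automorphisms generate a group $\EA_M(R)$, in which products are compositions of maps, read from right to left. It contains the translations and the elementary matrices, and hence $\SL_M(\kk)$. Note that $e_i(g)e_i(h)=e_i(g+h)$.

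For an $R$-algebra $A$, the group $\EA_M(R)$ acts on $A^M$. We write $a\sim b$ when two tuples lie in the same orbit. We will use the following remark repeatedly: \emph{if the entries of a tuple other than the $i$th generate $A$ over $R$, then the $i$th entry can be replaced by any element of $A$ without changing the orbit.} A closed embedding $\AA^n_R\to\AA^m_R$ is the same thing as a tuple $f\in R[x]^m$ whose entries generate $R[x]$.

\begin{eg}\label{eg-swap}
For such a tuple we have $(f,0^n)\sim(f,x)\sim(0^m,x)\sim(x,0^m)$. This gives the bound $M=m+n$ in Question~\ref{q-stable}.
\end{eg}

\subsection{Isotopies}
An \emph{isotopy} of an $R$-algebra $A$ is a tuple $F\in A[t]^m$ such that $R[t,F]=A[t]$. Geometrically, it is a family of closed embeddings of $\Spec A$ parametrized by a line. For $\tau\in A$, let $F(\tau)\in A^m$ be the result of substituting $\tau$ for $t$. The entries of $F(\tau)$ need not generate $A$, as one sees from $F=(x_1+t,0)$ and $\tau=-x_1$. However,
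\begin{equation}\label{eq-generate}
R[\tau,F(\tau)]=A\qquad\text{for every }\tau\in A.
\end{equation}

\begin{lem}\label{lem-scaling}
Let $f\in R[x]^m$ generate $R[x]$, with $f(0)=0$. Then $F=t^{-1}f(tx)$ is an isotopy of $R[x]$ with $F(1)=f$. Moreover $F(0)=Dx$ for an $m\times n$ matrix $D$ over $R$ that has a left inverse.
\end{lem}

\begin{proof}
Write $x=Q(f)$, where $Q$ is a tuple of polynomials without constant terms. Substituting $tx$ for $x$ gives $x=t^{-1}Q(tF)$, and the right side is polynomial in $t$ and $F$. At $t=0$ it is the linear part of $Q$ applied to $F(0)$.
\end{proof}

The next definition says that an isotopy becomes constant after dividing by the elements of an ideal.

\begin{defn}\label{def-triv}
An ideal $\fa\subseteq A$ \emph{trivializes} the isotopy $F$ if one can pass from $F$ to a tuple in $A^m$ by finitely many steps of the following kind. Choose one entry, let $C\subseteq A[t]$ be the $R[t]$-algebra generated by the other entries, and add to the chosen entry an element $b\in A[t]$ such that either $b\in C$ or $\fa b\subseteq C$.
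\end{defn}

\section{The double point locus}\label{sec-double}

In this section $R$ is a finitely generated $\kk$-algebra of dimension $d$, and
\[X_0=\Spec R,\qquad B=R[x,t],\qquad Z=\Spec B=X_0\times\AA^n\times\AA^1.\]
For Theorem~\ref{thm-main} only the case $R=\kk$ is needed.

By a \emph{pair} we mean a closed subscheme of length two in a fiber of $Z\to X_0\times\AA^1$. It consists of two distinct points, or of one point with a tangent direction. The pairs through a given point of $Z$ are parametrized by the blow-up of $\AA^n$ at a point, so they form a family of dimension $n$. For a tuple $T$ of elements of $B$, the \emph{double point locus} $Y(T)\subseteq Z$ is the set of points lying on a pair on which every entry of $T$ is constant.

\begin{lem}\label{lem-conductor}
Suppose that $B$ is finite over $C=R[t,T]$. Then $Y(T)$ is the zero set of the conductor $\{b\in B\mid bB\subseteq C\}$. In particular, $Y(T)$ is closed.
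\end{lem}

\begin{proof}
The conductor is an ideal of both rings, and it is the annihilator of the finite $C$-module $B/C$. Its zero set in $Z$ is therefore the preimage of the support of $B/C$. By Nakayama's lemma, a point of $\Spec C$ lies in this support exactly when the fiber of $Z\to\Spec C$ over it has length at least two. A point of $Z$ belongs to such a fiber exactly when it lies on a pair contained in its fiber.
\end{proof}

Fix an isotopy $F\in B^m$ of $R[x]$. Let $\cP$ be the affine space over $\kk$ whose points $P=(G,L)$ consist of an $m\times m$ matrix $G$ and an $(m-1)\times n$ matrix $L$. To $P$ we attach the tuples
\[(g_1,\dots,g_m)=GF,\qquad(\ell_1,\dots,\ell_{m-1})=Lx,\]
\[T_i=(\ell_1,\dots,\ell_i,g_{i+2},\dots,g_m)\qquad(0\leq i\leq m-1).\]
Each $T_i$ has $m-1$ entries, and these depend on distinct rows of $G$ and $L$. Set $Y_P=\bigcup_iY(T_i)$. For $\eta\in\kk^n$, let $\pi_\eta\colon Z\to X_0\times\AA^n$ be the map $(u,x,t)\mapsto(u,x-t\eta)$.

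\begin{lem}\label{lem-general}
Suppose that $m\geq n+d+3$.
\begin{enumerate}
\item For general $P$, the ring $B$ is finite over $R[t,T_i]$ for all $i$.
\item There is $\eta\in\kk^n$ such that $\pi_\eta(Y_P)$ is closed for general $P$.
\item For any $\eta$ and any point $p$ of $X_0\times\AA^n$, a general $P$ satisfies $p\notin\pi_\eta(Y_P)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Embed $Z$ in $X_0\times\AA^1\times\PP^m\times\PP^n$ by $(u,t,[1:F],[1:x])$. Let $\overline Z$ be the closure and put $\partial=\overline Z\setminus Z$, so that $\dim\partial\leq n+d$. Both $(u,t,F)$ and $(u,t,x)$ are closed embeddings of $Z$. Hence every point of $\partial$ lies at infinity in both $\PP^m$ and $\PP^n$.

Each entry of $T_i$ is given by a linear form on one of these two hyperplanes at infinity. The vanishing of all these forms at a given point of $\partial$ imposes $m-1$ independent linear conditions on $P$. Since $m-1>n+d$, for general $P$ the forms have no common zero on $\partial$. An entry of $T_i$ has a pole at any point of $\partial$ where its linear form is nonzero. As $\overline Z$ is proper over $X_0\times\AA^1$, the valuative criterion shows that $(u,t,T_i)\colon Z\to X_0\times\AA^1\times\AA^{m-1}$ is proper. It is affine, and so it is finite.

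(2) On any pair, some entry of $F$ and some entry of $x$ are nonconstant. The functions on a pair modulo constants form a space of dimension one. So the requirement that $T_i$ be constant on a given pair imposes $m-1$ independent linear conditions on $P$. The pairs with a marked point form a family of dimension $2n+d+1$. It follows that the constructible set $\{(z,P)\mid z\in Y_P\}$ has dimension at most
\[\dim\cP+(2n+d+1)-(m-1)\leq\dim\cP+n-1.\]
Project this set to $\AA^{n+1}\times\cP$ by forgetting $X_0$, and let $W$ be the closure of the image in $\PP^{n+1}\times\cP$. If $H$ is the hyperplane at infinity, then $H\times\cP$ has dimension $\dim\cP+n$, so it is not contained in $W$. We can therefore choose a $\kk$-point $o\in H$, the point at infinity in a direction $(\eta,1)$, such that $(o,P)\notin W$ for general $P$.

For such $P$, let $Y'\subseteq\AA^{n+1}$ be the closure of the image of $Y_P$. The projective closure of $Y'$ misses $o$, so the projection $(x,t)\mapsto x-t\eta$ from $o$ is finite on $Y'$. Thus $\pi_\eta$ is finite on $X_0\times Y'$. For general $P$, the subset $Y_P\subseteq X_0\times Y'$ is closed by (1) and Lemma~\ref{lem-conductor}, and hence so is its image.

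(3) The pairs with a marked point on the line $\pi_\eta^{-1}(p)$ form a family of dimension $n+1$. Each imposes $m-1>n+1$ conditions on $P$, as in (2). So for general $P$, no $T_i$ is constant on any of them.
\end{proof}

\begin{prop}\label{prop-cover}
Let $F\in R[x,t]^m$ be an isotopy of $R[x]$, with $m\geq n+d+3$. There is $\eta\in\kk^n$ such that the ideals trivializing the isotopy $F(x+t\eta,t)$ together generate the unit ideal of $R[x]$.
\end{prop}

\begin{proof}
Take $\eta$ as in Lemma~\ref{lem-general}(2), and put $x'=x-t\eta$ and $A=R[x']$. Then $B=A[t]$ and $F=F(x'+t\eta,t)$. So it suffices to prove that the ideals of $A$ trivializing $F$ generate $A$.

Let $P$ be a $\kk$-point of $\cP$ for which $G$ is invertible and the conclusions of Lemma~\ref{lem-general}(1) and (2) hold. Let $\fc_i$ be the conductor of $R[t,T_i]\subseteq B$, and set
\[\fa_P=A\cap\fc_0\cap\dots\cap\fc_{m-1}.\]
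By Lemma~\ref{lem-conductor}, the zero set of $\fa_P$ is the closure of $\pi_\eta(Y_P)$, which is $\pi_\eta(Y_P)$ itself. By Lemma~\ref{lem-general}(3), the ideals $\fa_P$ have no common zero. Hence they generate $A$.

It remains to see that $\fa_P$ trivializes $F$. The first row of $G$ does not occur in any $T_i$, so we may rescale it and assume that $\det G=1$. Then elementary matrices take $F$ to $(g_1,\dots,g_m)$. Now replace $g_1$ by $\ell_1$, then $g_2$ by $\ell_2$, and so on, and finally $g_m$ by $0$. When the entry in position $i+1$ is replaced, the other entries are those of $T_i$. Since $\fa_PB\subseteq R[t,T_i]$, this step is allowed by Definition~\ref{def-triv}. We arrive at $(Lx,0)=(Lx'+tL\eta,0)$. Subtracting multiples of $t$ gives $(Lx',0)\in A^m$.
\end{proof}

\section{Clearing denominators}\label{sec-denom}

Let $S$ be a domain containing $\kk$, and let $s\in S$ be nonzero. We will conjugate an elementary automorphism that is close to the identity modulo $s$ by an element of $\EA_M(S_s)$. The result should again be a product of elementary automorphisms, with no denominators.

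We use two identities, each checked by applying both sides to a point. Let $\gamma=e_j(g)$, and let $i\neq j$. Then
\begin{align}
\gamma\,e_i(h)\,\gamma^{-1}&=e_i(h\circ\gamma^{-1})&&\text{if $g$ omits $y_i$},\label{eq-conj1}\\
\gamma\,e_i(h)\,\gamma^{-1}&=e_i(h)\,e_j\big(g\circ e_i(h)-g\big)&&\text{if $h$ omits $y_j$}.\label{eq-conj2}
\end{align}
Below, $\eps$ is an indeterminate, and $\theta^{[K]}$ denotes the result of substituting $\eps^K$ for $\eps$ in $\theta$.

\begin{lem}\label{lem-denom0}
Suppose that $\chara\kk=0$ and $M\geq3$. Let $\sigma\in\EA_M(S_s)$, let $\lambda$ be an indeterminate, and fix an index $i_0$. Then for all large $N$,
\[\sigma^{-1}\,e_{i_0}(s^N\lambda)\,\sigma\in\EA_M(S[\lambda]).\]
\end{lem}

\begin{proof}
Call an element of $\EA_M(S_s[\lambda,\eps])$ \emph{small} if it is a product of factors of the form $e_i(\eps h)$. We claim:

\smallskip
\emph{If $\gamma\in\EA_M(S_s)$ and $\theta$ is small, then $\gamma\,\theta^{[K]}\gamma^{-1}$ is small for some $K\geq1$.}
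\smallskip

If $K$ works, so does every multiple of $K$. Hence the claim for the factors of $\theta$ implies it for $\theta$. Also, the elements $\gamma$ for which the claim holds for all small $\theta$ are closed under products.

Let $i,j,l$ be distinct indices and let $a,b\geq0$. By the binomial theorem and the invertibility of the Vandermonde matrix, there are $\beta_\nu\in\QQ$ with
\[y_j^ay_l^b=\sum_{\nu=0}^{a+b}\beta_\nu(y_l+\nu y_j)^{a+b}.\]
So if $h$ omits $y_i,y_j,y_l$ and $\alpha$ is a scalar, then
\begin{equation}\label{eq-polar}
e_i\big(\alpha^ah\,y_j^ay_l^b\big)=\prod_{\nu=0}^{a+b}e_l(-\nu\alpha y_j)\;e_i\big(\beta_\nu h\,y_l^{a+b}\big)\;e_l(\nu\alpha y_j).
\end{equation}
Taking $\alpha=1$, we see that every elementary automorphism is a product of elementary automorphisms whose polynomials omit at least two variables. We may therefore assume that $\gamma=e_j(g)$, where $g$ omits $y_j$ and another variable $y_l$. We may also assume that $\theta=e_i(\eps h')$ with $h'$ a single term in the variables $y_1,\dots,y_M$.

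If $i=j$, then $\gamma$ and $\theta$ commute. If $i=l$, then \eqref{eq-conj1} gives the claim with $K=1$. Otherwise write $h'=h\,y_j^ay_l^b$ as above, and take $K=a+1$. Then
\[\theta^{[K]}=e_i\big(\eps^a\cdot\eps h^{[K]}\,y_j^ay_l^b\big).\]
By \eqref{eq-polar} with $\alpha=\eps$, this is a product of factors $e_l(\pm\nu\eps y_j)$ and of factors $e_i(\eps h'')$ in which $h''$ omits $y_j$. The conjugates of the former are small by \eqref{eq-conj1}, and those of the latter are small by \eqref{eq-conj2}. This proves the claim.

Apply the claim to $\gamma=\sigma^{-1}$ and $\theta=e_{i_0}(\eps\lambda)$. It expresses $\sigma^{-1}e_{i_0}(\eps^K\lambda)\sigma$ as a finite product of factors $e_i(\eps h)$. Choose $N_0$ so that $s^{N_0}$ clears the denominators of all these $h$, and put $\eps=s^{N_0}$. This proves the lemma for $N=KN_0$. For larger $N$, substitute $s^{N-KN_0}\lambda$ for $\lambda$.
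\end{proof}

In arbitrary characteristic, two auxiliary variables take the place of \eqref{eq-polar}.

\begin{lem}\label{lem-denomp}
Let $\sigma\in\EA_M(S_s)$, and let it act trivially on two further coordinates $z,z'$. For each index $i_0\leq M$ there is $N\geq 1$ such that
\[\sigma^{-1}\,e_{i_0}(s^Nz)\,\sigma\in\EA_{M+2}(S).\]
\end{lem}

\begin{proof}
Now call an element of $\EA_{M+2}(S_s[\eps])$ \emph{small} if it is a product of factors of the following forms: $e_z(\eps h)$, $e_{z'}(\eps h)$, and $e_i(\eps h)$ with $i\leq M$ and $h$ omitting at least one of $z,z'$. Let $\gamma=e_j(g)$ be an elementary automorphism in $\EA_M(S_s)$. We claim that $\gamma\,\theta^{[2]}\gamma^{-1}$ is small whenever $\theta$ is.

It suffices to treat a single factor. For the first two forms, use \eqref{eq-conj1}. A factor of the third form with $i=j$ commutes with $\gamma$. Suppose that $\theta=e_i(\eps h)$ with $i\neq j$, and by symmetry that $h$ omits $z$. Then
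\[\theta^{[2]}=e_i(-\eps z)\;e_z\big({-\eps}h^{[2]}\big)\;e_i(\eps z)\;e_z\big(\eps h^{[2]}\big).\]
The conjugates of the factors $e_z(\pm\eps h^{[2]})$ are small by \eqref{eq-conj1}. By \eqref{eq-conj2}, the conjugate of $e_i(\pm\eps z)$ is a product of two factors of the third form, both omitting $z'$. This proves the claim.

By induction on the length of $\sigma$, the element $\sigma^{-1}e_{i_0}(\eps^Kz)\sigma$ is small for some $K$. Substituting a high power of $s$ for $\eps$ finishes the proof.
\end{proof}

\section{Upper bounds on the number of extra coordinates}\label{sec-bounds}

We can now prove the local-global principle. It holds for any domain $A$, and no dimension appears in it.

\begin{thm}\label{thm-localglobal}
Let $R\subseteq A$ be domains containing $\kk$, and let $F\in A[t]^m$ be an isotopy, with $m\geq2$. If the ideals that trivialize $F$ together generate $A$, then
\[(F(0),0^\kappa)\sim(F(1),0^\kappa).\]
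\end{thm}

\begin{proof}
For $\tau\in A$, put $E_\tau=(F(\tau),\tau,0^{\kappa-1})$. By \eqref{eq-generate}, the last $\kappa-1$ entries of $E_\tau$ can be replaced by arbitrary elements of $A$ without changing its orbit. The set
\[J=\{a\in A\mid E_{\tau+a}\sim E_\tau\text{ for all }\tau\in A\}\]
is an additive subgroup of $A$. It suffices to show that $1\in J$, since then
\[(F(0),0^\kappa)=E_0\sim E_1\sim(F(1),0^\kappa).\]
By hypothesis $1=\rho_1+\dots+\rho_q$, where each $\rho_j$ is a nonzero element of an ideal $\fa_j$ that trivializes $F$.

Suppose first that $\chara\kk=0$. We begin with the following claim.

\smallskip
\emph{Let $\fa$ trivialize $F$, and let $V\subseteq\fa$ be a nonzero finite dimensional $\kk$-subspace. For all large $N$, the group $J$ contains the $\kk$-span of the products of $N$ elements of $V$.}
\smallskip

Let $r_1,\dots,r_\mu$ be a basis of $V$, and let $c=(c_1,\dots,c_\mu)$ and $s$ be indeterminates. Put $S=R[c,s]$ and $r=\sum_\nu c_\nu r_\nu$. We make $A[c]$ into an $S$-algebra by sending $s$ to $r$.

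Consider a step in Definition~\ref{def-triv}, which adds an element $b$ to one entry. If $b\in C$, then $b$ is a polynomial in the other entries with coefficients in $R[t]$. If $\fa b\subseteq C$, then each $r_\nu b$ is such a polynomial $Q_\nu$, and
\[b=s^{-1}\sum_\nu c_\nu Q_\nu\qquad\text{in }A[c,t]_r.\]
In both cases the step is carried out by an elementary automorphism with coefficients in $S_s[t]$. We regard $t$ as an $(m+1)$st coordinate and compose the steps. This gives $\sigma\in\EA_{m+1}(S_s)$ and $v\in A^m$ with
\begin{equation}\label{eq-sigma}
\sigma(F(t),t)=(v,t).
\end{equation}
Neither $v$ nor the coefficients of $\sigma$ involve $t$. So \eqref{eq-sigma} remains true with $t+r^N\lambda$ in place of $t$, where $\lambda$ is another indeterminate. Therefore $\Theta=\sigma^{-1}e_{m+1}(s^N\lambda)\sigma$ satisfies
\begin{equation}\label{eq-theta}
\Theta(F(t),t)=\big(F(t+r^N\lambda),\,t+r^N\lambda\big).
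\end{equation}
By Lemma~\ref{lem-denom0}, for all large $N$ we have $\Theta\in\EA_{m+1}(S[\lambda])$. Both sides of \eqref{eq-theta} then have entries in the domain $A[c,\lambda,t]$, and so the identity holds there.

Now specialize $c$ and $\lambda$ to elements of $\kk$, and $t$ to any $\tau\in A$. Then $r$ becomes an arbitrary element of $V$, and $\Theta$ becomes an element of $\EA_{m+1}(R[s])$. We view it as an element of $\EA_{m+2}(R)$ that fixes the last coordinate $s$. With $\tau'=\tau+\lambda r^N$, we obtain
\[E_\tau\sim(F(\tau),\tau,r)\sim(F(\tau'),\tau',r)\sim E_{\tau'}.\]
Hence $\lambda r^N\in J$ for all $\lambda\in\kk$ and $r\in V$. In characteristic zero, the $N$th powers of elements of $V$ span the same space as the products of $N$ elements of $V$. This proves the claim.

Let $V_j\subseteq\fa_j$ be the span of those monomials of degree $q$ in $\rho_1,\dots,\rho_q$ in which $\rho_j$ occurs. Choose $N$ so large that the claim holds for each of $V_1,\dots,V_q$, and expand
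\[1=(\rho_1+\dots+\rho_q)^{qN}.\]
In each monomial of the expansion, some $\rho_j$ occurs at least $N$ times. That monomial is then a product of $N$ elements of $V_j$. Thus $1\in J$, which completes the proof in characteristic zero.

Now suppose that $\chara\kk>0$, so that $\kappa=4$. Fix $j$, put $S=R[s]$, and send $s$ to $\rho_j$. As above, there is $\sigma\in\EA_{m+1}(S_s)$ satisfying \eqref{eq-sigma}. By Lemma~\ref{lem-denomp}, for some $N_j$ the automorphism $\sigma^{-1}e_{m+1}(s^{N_j}z)\sigma$ belongs to $\EA_{m+3}(R[s])$. We view it as an element of $\EA_{m+4}(R)$, with $z,z',s$ as the last three coordinates. For any $\tau,w\in A$, the computation that gave \eqref{eq-theta} shows that it sends
\[(F(\tau),\tau,w,0,\rho_j)\quad\text{to}\quad(F(\tau'),\tau',w,0,\rho_j),\qquad\text{where }\tau'=\tau+\rho_j^{N_j}w.\]
Hence $\rho_j^{N_j}A\subseteq J$. The elements $\rho_j^{N_j}$ generate the unit ideal, so again $1\in J$.
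\end{proof}

We deduce the main theorem for families of embeddings. We will use Bass's stable range theorem \cite{Bass}: over a noetherian ring of dimension $d$, the elementary matrices act transitively on the unimodular columns of any length at least $d+2$.

\begin{thm}\label{thm-family}
Let $R$ be a finitely generated $\kk$-domain of dimension $d$, and suppose that $f\in R[x]^m$ generates $R[x]$ over $R$. If
\[M\geq\max\{m,\,n+d+3\}+\kappa,\]
then $(f,0^{M-m})$ and $(x,0^{M-n})$ lie in the same $\EA_M(R)$-orbit.
\end{thm}

\begin{proof}
After appending zeros to $f$ we may assume that $m=M-\kappa\geq n+d+3$. After a translation we may assume that $f(0)=0$. Let $F$ and $D$ be as in Lemma~\ref{lem-scaling}, and choose $\eta$ by Proposition~\ref{prop-cover}. The isotopy $F(x+t\eta,t)$ takes the value $Dx$ at $t=0$ and the value $f(x+\eta)$ at $t=1$. Theorem~\ref{thm-localglobal} gives
\[(f(x+\eta),0^\kappa)\sim(Dx,0^\kappa).\]

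Next we reduce $D$ by elementary row operations. Suppose that its first $j<n$ columns are the first $j$ standard basis vectors. Since $D$ has a left inverse, the last $m-j$ entries of the next column generate the unit ideal. As $m-j\geq d+2$, Bass's theorem turns them into $(1,0,\dots,0)$, and we can then clear the first $j$ entries of that column. The earlier columns are unchanged. By induction, $Dx\sim(x,0^{m-n})$.

Thus $(f(x+\eta),0^\kappa)\sim(x,0^{M-n})$. Substituting $x-\eta$ for $x$ commutes with the action of $\EA_M(R)$, and so
\[(f,0^\kappa)\sim(x-\eta,0^{M-n})\sim(x,0^{M-n}).\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Apply Theorem~\ref{thm-family} with $R=\kk$ and $d=0$. The condition $M\geq\max\{m,n+3\}+\kappa$ is case (1) when $\kappa=2$, and it is implied by case (2) for either value of $\kappa$.
\end{proof}

\section{Automorphisms, projections and cylinders}\label{sec-conseq}

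In this section $\chara\kk=0$. We start with the case $m=n$ of Theorem~\ref{thm-main}.

\begin{cor}\label{cor-aut}
For every automorphism $\phi$ of $\AA^n$ there is $\Psi\in\EA_{n+5}(\kk)$ with $\Psi(x,0^5)=(\phi(x),0^5)$.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm-main} to $f=\phi$, and take $\Psi=\Phi^{-1}$.
\end{proof}

So two embeddings of any affine variety in $\AA^n$ that differ by an automorphism differ by a product of elementary automorphisms in $\AA^{n+5}$. The corollary does not assert that $\phi$ is stably tame, since $\Psi$ need not equal $\phi\times\mathrm{id}$.

We return to projections. Let $\Sec(f)\subseteq\AA^m$ be the closure of the union of the lines joining two distinct points of $f(\AA^n)$. The bound $2n+2$ comes from the expected dimension $2n+1$ of this variety. The next result uses its actual dimension, as the upper bounds of \cite[Section~4]{DJ} do for separating sets.

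\begin{cor}\label{cor-secant}
Let $f\colon\AA^n\to\AA^m$ be a closed embedding, with $m\geq n+5$.
\begin{enumerate}
\item The embedding $f$ is rectifiable if and only if, for some automorphism $\Phi$ of $\AA^m$, the first $m-2$ entries of $\Phi\circ f$ give a closed embedding.
\item If $\dim\Sec(f)\leq m-2$, then $f$ is rectified by an element of $\EA_m(\kk)$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) A rectifying automorphism has the stated property. Conversely, suppose that the first $m-2$ entries $f'$ of $\Phi\circ f$ generate $\kk[x]$. Then $\Phi\circ f\sim(f',0,0)$, and Theorem~\ref{thm-main} applies to $f'$ with $M=m$.

(2) The projective closure of $\Sec(f)$ meets the hyperplane at infinity in dimension at most $m-3$. So a general line at infinity misses it. This closure contains the closure of $f(\AA^n)$ and all of its secant lines. It also contains the tangent lines to $f(\AA^n)$, as these are limits of secant lines. Projection from the chosen line is therefore finite, injective and unramified on $f(\AA^n)$, and so it is a closed embedding. Hence the condition in (1) holds with $\Phi\in\SL_m(\kk)$, and the proof of (1) uses only elementary automorphisms.
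\end{proof}

To an embedding $f$ with ideal $I\subseteq\kk[y_1,\dots,y_m]$, one attaches the extended Rees algebra $\mathcal{R}(f)=\kk[y][u,u^{-1}I]$. Asanuma \cite{Asa} showed that these algebras are stably polynomial, which links the embedding problem to the cancellation problem. A bounded number of variables always suffices.

\begin{cor}
If $M=\max\{m+2,n+5\}$, then $\Spec\mathcal{R}(f)\times\AA^{M-m}\cong\AA^{M+1}$. In particular, if $g\in\kk[y_0,\dots,y_n]$ defines a hypersurface isomorphic to $\AA^n$, then
\[\{uv=g(y)\}\times\AA^4\cong\AA^{n+6}.\]
\end{cor}

\begin{proof}
The ideal of $(f,0^{M-m})$ is generated by $I$ and the new variables $z_i$. Its extended Rees algebra is the polynomial ring over $\mathcal{R}(f)$ in the elements $u^{-1}z_i$. By Theorem~\ref{thm-main}, this algebra is isomorphic to the extended Rees algebra of a linear subspace of $\AA^M$, which is a polynomial ring in $M+1$ variables. For a hypersurface, $\mathcal{R}(f)=\kk[y,u,v]/(uv-g)$ and $M-m=4$.
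\end{proof}

Theorem~\ref{thm-family} gives a statement about all affine varieties, in which a factor $\AA^n$ has no effect on the number of extra coordinates.

\begin{cor}\label{cor-cylinder}
Let $X_0\subseteq\AA^e$ be an integral closed subvariety, possibly singular. Any two closed embeddings $X_0\times\AA^n\to\AA^m$ lie in the same $\EA_{m+e+5}(\kk)$-orbit after $e+5$ zeros are appended.
\end{cor}

\begin{proof}
Let $R=\kk[X_0]=\kk[u_1,\dots,u_e]$, and let $f$ be a closed embedding. Then $f$ generates $R[x]$ over $\kk$, so $(f,0^5,0^e)\sim(f,0^5,u)$. As $m\geq n+\dim X_0$, Theorem~\ref{thm-family} takes $(f,0^5)$ to $(x,0^{m+5-n})$ by elementary automorphisms over $R$. Their coefficients are polynomials in $u$. So they lift to elementary automorphisms over $\kk$ that take $(f,0^5,u)$ to $(x,0^{m+5-n},u)$. This last tuple does not depend on $f$.
\end{proof}

\begin{eg}
The smooth affine toric variety $\mathbb{G}_m^d\times\AA^n$ falls under Corollary~\ref{cor-cylinder} with $e=d+1$. Likewise, let $G$ be a reductive group and $V$ a representation for which $\kk[V]^G$ has $e$ generators, and add any number of trivial summands to $V$. Any two generating sets of the resulting invariant ring that have the same size are related by elementary automorphisms once $e+5$ zeros are appended.
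\end{eg}

Theorem~\ref{thm-main} shows that any obstruction to rectifiability in codimension at least three vanishes after two coordinates are added. We do not know whether such an obstruction exists.

\begin{ques}
Is every closed embedding $\AA^n\to\AA^m$ with $m\geq n+3$ rectifiable?
\end{ques}

\end{document}
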